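\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[capitalize]{cleveref}
\setlist[itemize]{leftmargin=2.5em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\crefname{claim}{Claim}{Claims}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{The multicolour Erd\H{o}s--Hajnal exponent is one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a complete graph $H$ whose edges are coloured from a set of $q$ colours. Erd\H{o}s and Hajnal showed in 1989 that every $q$-colouring of $K_n$ with no copy of $H$ has a set of $2^{c\sqrt{\log n}}$ vertices on which some colour is absent, and they conjectured that this could be improved to a power of $n$. Hajebi recently refuted the conjecture for $q\ge3$, but the true order of growth remained unknown.

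We show that the original bound is essentially the truth. For every $q\ge3$ there is a four-vertex $H$ for which one cannot guarantee more than $2^{C\sqrt{\log n\log\log n}}$ vertices. For $q\ge4$ we obtain a dichotomy: for every $H$, the answer is either polynomial or $2^{(\log n)^{1/2+o(1)}}$.

The same construction shows that the largest acyclic set guaranteed in an oriented graph with no directed triangle has size $2^{(\log n)^{1/2+o(1)}}$, and that the three-colour Ramsey number of the hedgehog is $t^{(\log t)^{1+o(1)}}$. The construction needs a spare colour, and does not apply when $q=2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, logarithms are binary and $[k]=\{1,\ldots,k\}$. A \emph{$q$-colouring} $G$ consists of a finite set of vertices, together with a colour from $\{0,\ldots,q-1\}$ for each pair of them. We write $|G|$ for the number of vertices. A set of vertices \emph{misses} a colour if none of its pairs has that colour. A \emph{copy} of $H$ in $G$ is a colour-preserving injection from $H$ to $G$, and $G$ is \emph{$H$-free} if there is none.

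For a $q$-colouring $H$ with $|H|\ge2$, let $f_H(n)$ be the largest $t$ such that every $H$-free $q$-colouring with $n$ vertices has a set of $t$ vertices that misses some colour. When $q=2$, this is the size of the clique or stable set that can be guaranteed in a graph with a forbidden induced subgraph. Erd\H{o}s and Hajnal~\cite{EH} proved:

\begin{theorem}\label{thm:EH}
For every $q\ge2$ and every $q$-colouring $H$, there exists $c>0$ such that $f_H(n)\ge2^{c\sqrt{\log n}}$.
\end{theorem}

They conjectured that $f_H(n)$ is always at least a power of $n$. Most work has concerned two colours. There, Alon, Pach and Solymosi~\cite{APS} reduced the question to prime graphs, and Nguyen, Scott and Seymour~\cite{NSS4,NSS7} settled it for an infinite family of prime graphs and for the five-vertex path. All paths were handled this year~\cite{Ng,HZZ}. For general $H$ and $q=2$, Buci\'c, Nguyen, Scott and Seymour~\cite{BNSS} raised the bound of \cref{thm:EH} to $2^{c\sqrt{\log n\log\log n}}$.

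With more colours, two small colourings play a special part. A \emph{rainbow triangle} has three vertices and uses three colours. A \emph{double path} has four vertices and uses two colours, each forming a three-edge path. Fox, Grinshpun and Pach~\cite{FGP} showed that $f_H$ is polynomial when $q=3$ and $H$ is a rainbow triangle. Very recently, Hajebi~\cite{Haj} showed that it is not polynomial for a rainbow triangle when $q\ge4$, nor for a double path when $q\ge3$. In these two cases his Theorem~2.7 gives
\[f_H(n)\le 2^{O((\log n)^{9/10})}\qquad\text{and}\qquad f_H(n)\le2^{O((\log n)^{16/17})}\]
respectively. This leaves the basic quantitative question: how far can the exponent $1/2$ in \cref{thm:EH} be raised? We show that it cannot be raised at all.

\begin{theorem}\label{thm:simple}
Let $q\ge3$, and let $H$ be a $q$-colouring that contains a double path. There exists $C$ such that for all $n\ge3$,
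\[f_H(n)\le2^{C\sqrt{\log n\log\log n}}.\]
\end{theorem}

Almost every large $q$-colouring contains a double path, so this is the typical behaviour. The upper bound also has exactly the form of the lower bound of~\cite{BNSS}. Consequently any argument that improves~\cite{BNSS} by more than a constant factor in the exponent must fail for three colours.

With four or more colours we can describe what happens for every $H$. A \emph{join} of two colourings is obtained from their disjoint union by giving all the new pairs one and the same colour. A colouring is \emph{decomposable} if it can be built from one-vertex colourings by repeated joins. For two colours, these are the cographs.

\begin{theorem}\label{thm:dichotomy}
Let $H$ be a $q$-colouring with $|H|\ge2$, where either $q\ge4$, or $q=3$ and $H$ misses a colour. There exist $c,C>0$ such that for all $n\ge3$:
\begin{itemize}
\item if $H$ is decomposable, then $f_H(n)\ge n^c$; and
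\item otherwise, $2^{c\sqrt{\log n}}\le f_H(n)\le2^{C\sqrt{\log n\log\log n}}$.
\end{itemize}
\end{theorem}

For $q\ge4$, Hajebi~\cite[Corollary~2.8]{Haj} had already determined when $f_H$ is polynomial. What is new is that in all other cases $f_H$ falls to the bottom of the range allowed by \cref{thm:EH}, with nothing in between.

Both theorems come from one construction, in which colour $0$ is spare.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that whenever $3\le q\le n$, there is a $q$-colouring with $n$ vertices in which:
\begin{itemize}
\item every nonempty set that misses colour $0$ induces a decomposable colouring; and
\item no set of at least $2^{C\sqrt{\log n\,\log(q\log n)}}$ vertices misses a colour.
\end{itemize}
\end{theorem}

The first condition is modelled on~\cite[Theorem~2.7]{Haj}, where it is obtained for sets of bounded size. Our proof is different, and uses nothing from~\cite{Haj}.

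Once $q\ge\log n$, \cref{thm:main} is optimal up to the value of $C$. Let $g(n,q)$ be the largest $t$ such that every $n$-vertex $q$-colouring, in which no triangle has three distinct nonzero colours, has a set of $t$ vertices that misses some colour.

\begin{theorem}\label{thm:many}
There are absolute constants $c,C>0$ such that for $4\le q\le n$,
\[2^{c\sqrt{\log n\,\log q}}\le g(n,q)\le2^{C\sqrt{\log n\,\log(q\log n)}}.\]
\end{theorem}

The construction applies to digraphs as well. An \emph{oriented graph} is a digraph with no loops and at most one arc between any two vertices. For a tournament $H$, let $\vec f_H(n)$ be the largest $t$ such that every $n$-vertex oriented graph not containing $H$ has an acyclic set of $t$ vertices. Harutyunyan, McDiarmid and Puig i Surroca conjectured that $\vec f_H$ is always polynomial (see~\cite{HLNT,Haj}), and Hajebi showed that this fails whenever $H$ is not transitive. We will prove:

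\begin{theorem}\label{thm:oriented}
For every non-transitive tournament $H$, there exist $c,C>0$ such that for all $n\ge3$,
\[2^{c\sqrt{\log n}}\le\vec f_H(n)\le2^{C\sqrt{\log n\log\log n}}.\]
\end{theorem}

In \cref{sec:cor} we give two further consequences, one for the Ramsey numbers of hedgehogs and one for the multicolour form of R\"odl's theorem.

Three things are not settled here. The first is the case $q=2$: our colourings have large sets that miss colour $0$, and are decomposable there, but they are unrestricted on the pairs of colour $0$. With only one other colour this excludes nothing. The second is the factor $\sqrt{\log\log n}$ between the exponents in \cref{thm:dichotomy}. The third is the case when $q=3$ and $H$ uses all three colours but contains no double path.

\section{The colouring, and a sketch of the proof}\label{sec:sketch}

Let $K,Q$ be integers with $K\ge2$ and $2\le Q\le2^K$. We will give colours from $[Q]$ to some of the pairs of $V=\{0,1\}^K$, and leave the others blank. Define
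\[\lambda=\sqrt{K\log(KQ)},\qquad k=\lceil K/\lambda\rceil,\qquad w=2^{\lceil40\lambda\rceil},\qquad M=w^7.\]
Since $2\le\log(KQ)\le2K$, we have $\lambda\ge2$ and $\log(KQ)\le2\lambda$. It follows that
\begin{equation}\label{eq:params}
k\le K,\qquad w\ge(KQ)^{20},\qquad w^k\ge2^{40K},\qquad (KQ)^{k+1}\le2^{5\lambda}.
\end{equation}

The \emph{level} of a pair of distinct vertices is the first coordinate in which they differ. A \emph{cell} is a member of $[K]\times[M]$. Each vertex $x\in V$ will carry:
\begin{itemize}
\item a \emph{label} $\ell_j(x)\in[M]$ for each $j\in[K]$; and
\item a \emph{table}, which has an \emph{entry} $\tau_x(j,z)\in\{0,1,\ldots,Q\}$ in each cell $(j,z)$.
\end{itemize}
Two vertices \emph{clash} in a cell if their entries there are nonzero and different. They are \emph{$j$-compatible} if they clash in no cell $(i,z)$ with $i<j$. A pair $\{x,y\}$ of level $j$ receives the colour $a\in[Q]$ if $x,y$ are $j$-compatible and
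\[\tau_x(j,\ell_j(y))=\tau_y(j,\ell_j(x))=a.\]
All other pairs are \emph{blank}.

Whatever the labels and tables are, this rule has the following effect.

\begin{lemma}\label{lem:triangle}
Let $x,x',y$ be distinct vertices such that none of their three pairs is blank. If $\{x,y\}$ and $\{x',y\}$ have the same level, then they have the same colour. Consequently, every nonempty set with no blank pair induces a decomposable colouring.
\end{lemma}

\begin{proof}
Let $j$ be the common level, and let $z=\ell_j(y)$. The two colours are $\tau_x(j,z)$ and $\tau_{x'}(j,z)$. Since coordinates take only two values, $x$ and $x'$ agree in the first $j$ coordinates, and so $\{x,x'\}$ has level greater than $j$. This pair is not blank, so $x,x'$ do not clash in $(j,z)$. Hence the two colours are equal.

Now let $U$ have no blank pair, with $|U|\ge2$. Split $U$ into $U_0,U_1$ according to the first coordinate that is not constant on $U$. All pairs between $U_0$ and $U_1$ have the same level. Any two of them that share a vertex have the same colour, and so they all do. Thus $U$ is a join of $U_0$ and $U_1$, and induction on $|U|$ proves \cref{lem:triangle}.
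\end{proof}

The work lies in making every colour appear in every large set. We prove this in a slightly stronger form, which is needed for oriented graphs.

\begin{theorem}\label{thm:core}
The labels and tables can be chosen so that every $S\subseteq V$ with $|S|\ge2^{600\lambda}$ includes disjoint nonempty sets $X,Y$ with the following properties:
\begin{itemize}
\item for some $j$, every pair $\{x,y\}$ with $x\in X$ and $y\in Y$ has level $j$, and $x_j=0$, $y_j=1$;
\item for all $X'\subseteq X$ and $Y'\subseteq Y$ with $|X'|\ge|X|/2$ and $|Y'|\ge|Y|/2$, every colour in $[Q]$ appears between $X'$ and $Y'$.
\end{itemize}
\end{theorem}

Here is the idea. We choose everything at random, with the tables so sparse that a typical pair of vertices does not clash, but dense enough that each vertex has many nonzero entries at each level. Let $W$ be a large set, and split it at its first nonconstant coordinate $j$. Three things might stop us from finding a given colour between the two sides:
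\begin{itemize}
\item many pairs in $W$ clash;
\item one side is much smaller than the other; or
\item the vertices on one side use too few labels at level $j$.
\end{itemize}

In the first case, some cell will be nonzero for many vertices of $W$. We keep the vertices that have the most common nonzero entry there, and from then on that cell causes no clashes. In the second case we discard the small side. In the third we keep only the offending vertices.

Steps of the second kind together lose only a constant factor. A step of the first or third kind loses a factor that is polynomial in $KQ$, but it leaves a set in which \emph{every} vertex satisfies a new condition of probability about $1/w$ or less. As there are only $2^K$ vertices, this can happen only about $k$ times. So it is enough to start with $w^{O(1)}(KQ)^{O(k)}$ vertices, and the parameters were chosen to balance these two factors.

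Sorting pairs by their first differing coordinate is familiar from the stepping-up constructions of Ramsey theory, and the restriction process is a density increment argument. The main new ingredient is the rule about clashes.

\section{Some lemmas about random tables}\label{sec:random}

Put
\[p=w^{-5},\qquad \gamma=w^{-6},\qquad m=w^{12}.\]
Choose each label uniformly from $[M]$. Let each entry take each value in $[Q]$ with probability $p$, and be $0$ otherwise. All these choices are independent. We will show that each of three properties holds with probability more than $2/3$. Note that $m\ge M$.

The first says that a large set cannot concentrate its nonzero entries in a few cells.

\begin{lemma}\label{lem:cells}
With probability more than $2/3$, the following holds. For every $W\subseteq V$ with $|W|\ge m$, and every set $Z$ of at most $2kw^4$ cells, the tables of the vertices of $W$ have in total at most $k|W|$ nonzero entries in the cells of $Z$.
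\end{lemma}

\begin{proof}
Fix $W$ and $Z$, and let $s=|W|$. By \eqref{eq:params}, the probability of failure is at most
\[\binom{s|Z|}{ks}(Qp)^{ks}\le\left(\frac{e|Z|Qp}{k}\right)^{ks}\le\left(\frac{2eQ}{w}\right)^{ks}\le w^{-ks/2}\le2^{-20Ks}.\]
For given $s$, there are at most $2^{Ks}$ choices of $W$, and at most $2^{KM}\le2^{Ks}$ choices of $Z$. Since $\sum_{s\ge m}2^{-18Ks}<1/3$, this proves \cref{lem:cells}.
\end{proof}

Say that $j\in[K]$ is \emph{narrow} for $W$ if $\ell_j$ takes at most $w^6$ different values on $W$.

\begin{lemma}\label{lem:labels}
With probability more than $2/3$, for every $W\subseteq V$ with $|W|\ge m$, fewer than $k$ members of $[K]$ are narrow for $W$.
\end{lemma}

\begin{proof}
Fix $W$ with $|W|=s$, fix $k$ members $j$ of $[K]$, and for each of them fix a set of at most $w^6$ labels. The probability that, for each chosen $j$, all the labels $\ell_j(x)$ with $x\in W$ lie in the chosen set is at most $w^{-ks}\le2^{-40Ks}$. The number of choices is at most $2^{Ks}\cdot2^K\cdot2^{Mk}\le2^{3Ks}$. Summing over $s\ge m$ proves \cref{lem:labels}.
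\end{proof}

For the third property we use Janson's inequality~\cite[Theorem~2.14]{JLR}, in the following form.

\begin{theorem}\label{thm:janson}
Let $R$ be a random subset of a finite set, containing each element independently, and let $D_1,\ldots,D_N$ be nonempty subsets of that set. Let $\mu=\sum_i\Pr(D_i\subseteq R)>0$, and let $\Delta$ be the sum of $\Pr(D_i\cup D_{i'}\subseteq R)$ over all ordered pairs $(i,i')$ with $D_i\cap D_{i'}\ne\emptyset$, including those with $i=i'$. Then the probability that $R$ includes no $D_i$ is at most $\exp(-\mu^2/(2\Delta))$.
\end{theorem}

\begin{lemma}\label{lem:pairs}
With probability more than $2/3$, the following holds for all $j\in[K]$, all $a\in[Q]$, and all integers $s\ge m$. Let $X,Y\subseteq V$ be disjoint, and suppose that:
\begin{itemize}
\item $s/(4K)\le|X|,|Y|\le s$;
\item $\ell_j$ takes no value more than $\gamma s$ times on $X\cup Y$; and
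\item at least half of the pairs in $X\times Y$ are $j$-compatible.
\end{itemize}
Then there is a $j$-compatible pair $(x,y)\in X\times Y$ with $\tau_x(j,\ell_j(y))=\tau_y(j,\ell_j(x))=a$.
\end{lemma}

\begin{proof}
Fix $j,a,s,X,Y$. Reveal all the labels, and all the entries in cells $(i,z)$ with $i<j$. This determines whether the hypotheses hold, and we may assume that they do. Let $N\ge s^2/(32K^2)$ be the number of $j$-compatible pairs in $X\times Y$.

Let $R$ be the set of all $(v,z)\in(X\cup Y)\times[M]$ with $\tau_v(j,z)=a$. These entries have not been revealed, so $R$ contains each element independently with probability $p$. For each $j$-compatible $(x,y)\in X\times Y$, let
\[D_{xy}=\{(x,\ell_j(y)),\,(y,\ell_j(x))\}.\]
We need $R$ to include one of these sets. In the notation of \cref{thm:janson}, $\mu=Np^2$.

If $(x',y')\ne(x,y)$ and $D_{x'y'}$ meets $D_{xy}$, then either $x'=x$ and $\ell_j(y')=\ell_j(y)$, or $y'=y$ and $\ell_j(x')=\ell_j(x)$. For given $(x,y)$ there are at most $2\gamma s$ such pairs, and for each of them $|D_{xy}\cup D_{x'y'}|=3$. As $\gamma sp\ge1$, we obtain
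\[\Delta\le N(p^2+2\gamma sp^3)\le3N\gamma sp^3.\]
Hence, by \eqref{eq:params},
\[\frac{\mu^2}{2\Delta}\ge\frac{Np}{6\gamma s}=\frac{Nw}{6s}\ge\frac{ws}{192K^2}\ge10Ks.\]
So the probability of failure is at most $e^{-10Ks}$. For given $s$, the number of choices of $j,a,X,Y$ is at most $KQ(2^K+1)^{2s}\le2^{6Ks}$. Summing over $s\ge m$ proves \cref{lem:pairs}.
\end{proof}

\section{Finding all the colours}\label{sec:find}

\begin{proof}[Proof of \cref{thm:core}]
Fix labels and tables satisfying the conclusions of \cref{lem:cells,lem:labels,lem:pairs}. Let $\eta=1/(64K^3)$. Since $Q/\eta\le(KQ)^6$ and $2K\le KQ$, it follows from \eqref{eq:params} that
\begin{equation}\label{eq:size}
4m\,(Q/\eta)^{k+1}(2K)^k\le4w^{12}\,2^{35\lambda}\le2^{600\lambda}\le|S|.
\end{equation}

Let $W\subseteq V$ with $|W|\ge2$. The \emph{weight} of a cell is the fraction of the vertices of $W$ that have a nonzero entry there. A cell is \emph{settled} for $W$ if all vertices of $W$ have the same nonzero entry there. Let $j=j(W)$ be the first coordinate that is not constant on $W$, and let $W_0,W_1$ be the sets of vertices of $W$ whose $j$th coordinate is $0,1$ respectively. A vertex $x\in W$ is \emph{common} if more than $\gamma|W|$ vertices $v\in W$ satisfy $\ell_j(v)=\ell_j(x)$. Thus $\ell_j$ takes fewer than $w^6$ values on the common vertices.

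Start with $W=S$. As long as one of the following steps is available, perform the first that is.
\begin{enumerate}[label=(\arabic*)]
\item Suppose that some unsettled cell has weight at least $\eta$. Replace $W$ by the set of its vertices that have the most frequent nonzero entry in that cell.
\item Suppose that $|W_i|<|W|/K$ for some $i\in\{0,1\}$. Replace $W$ by $W_{1-i}$.
\item Suppose that $W_i$ has at least $|W|/(2K)$ common vertices, for some $i\in\{0,1\}$. Replace $W$ by the set of common vertices in $W_i$.
\end{enumerate}

\begin{claim}\label{claim:stop}
The process stops, and when it does, $|W|\ge m$.
\end{claim}

\begin{proof}
Steps of the three types keep at least a fraction $\eta/Q$, $1-1/K$ and $1/(2K)$ of $W$, respectively. The number $j(W)$ never decreases, and it increases at each step of type (2) or (3). So there are at most $K$ steps of type (2), and together they keep at least a fraction $(1-1/K)^K\ge1/4$. By \eqref{eq:size}, we have $|W|\ge m$ as long as there have been at most $k+1$ steps of type (1) and at most $k$ of type (3).

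Each step of type (1) settles a new cell, and settled cells remain settled. By \cref{lem:cells}, a set of size at least $m$ cannot have $k+1$ settled cells. Each step of type (3) makes the current value of $j$ narrow, and it remains narrow; and different steps of type (3) have different values of $j$. By \cref{lem:labels}, a set of size at least $m$ cannot have $k$ narrow values. So we never complete a $(k+1)$th step of type (1), or a $k$th step of type (3). This proves \cref{claim:stop}.
\end{proof}

From now on $W$ is the final set, $s=|W|$, and $j=j(W)$.

\begin{claim}\label{claim:clash}
At most $s^2/(32K^2)$ ordered pairs of vertices of $W$ clash in some cell.
\end{claim}

\begin{proof}
No two vertices of $W$ clash in a settled cell, and at most $\theta^2s^2$ ordered pairs clash in a cell of weight $\theta$. So it suffices to show that the squares of the weights of the unsettled cells sum to at most $1/(32K^2)$.

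Call a cell \emph{heavy} if its weight is at least $w^{-4}$. There are fewer than $2kw^4$ heavy cells, because otherwise $2kw^4$ of them would contain at least $2ks$ nonzero entries, contrary to \cref{lem:cells}. We may therefore apply \cref{lem:cells} to the set of all heavy cells, and deduce that their weights sum to at most $k$. Since step (1) is not available, each unsettled cell has weight less than $\eta$. So the heavy unsettled cells contribute at most $k\eta\le1/(64K^2)$ to the sum of squares. The cells that are not heavy contribute at most
\[KMw^{-8}=K/w\le1/(64K^2).\]
This proves \cref{claim:clash}.
\end{proof}

Let $X$ and $Y$ be the sets of vertices in $W_0$ and $W_1$, respectively, that are not common. They satisfy the first bullet of the theorem. Since steps (2) and (3) are not available, $|X|,|Y|\ge s/(2K)$.

Let $X',Y'$ be as in the second bullet, and let $a\in[Q]$. Then $s/(4K)\le|X'|,|Y'|\le s$, and $\ell_j$ takes no value more than $\gamma s$ times on $X'\cup Y'$. Moreover $|X'||Y'|\ge s^2/(16K^2)$, so by \cref{claim:clash} at least half of the pairs in $X'\times Y'$ are $j$-compatible. The pair provided by \cref{lem:pairs} has level $j$, and therefore has colour $a$. This proves \cref{thm:core}.
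\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Let $K=\lceil\log n\rceil$ and $Q=q$, and take the labels and tables of \cref{thm:core}. Give colour $0$ to the blank pairs and to the pairs of colour $q$, and keep any $n$ vertices. A set that misses colour $0$ has no blank pair, and so is decomposable by \cref{lem:triangle}. Every set of at least $2^{600\lambda}$ vertices originally contained all the colours in $[q]$, and so now contains all of $0,\ldots,q-1$. Since $\lambda\le2\sqrt{\log n\,\log(q\log n)}$, this proves \cref{thm:main}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We need \cref{thm:EH} for oriented graphs as well as for colourings. The argument of Erd\H{o}s and Hajnal covers both, and we include it for completeness.

\begin{lemma}\label{lem:classical}
For every $q$-colouring $H$ with $|H|\ge2$, there exists $c>0$ such that $f_H(n)\ge2^{c\sqrt{\log n}}$. The same holds for $\vec f_H(n)$, for every tournament $H$ with $|H|\ge2$.
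\end{lemma}

\begin{proof}
Let $H$ have vertex set $[h]$, and let $G$ have $n\ge2$ vertices and contain no copy of $H$. In the coloured case, let $\alpha_a(W)$ be the largest size of a subset of $W$ that misses colour $a$, let $\pi(W)=\prod_a\alpha_a(W)$, and let $t=\max_a\alpha_a(V(G))$. In the oriented case, let $\pi(W)$ be the largest size of an acyclic subset of $W$, and let $t=\pi(V(G))$. Thus $t\ge2$. Put $\vep=1/(2t)$ and $\rho=\vep^h/(4h^2)$.

\begin{claim}\label{claim:double}
Every $W\subseteq V(G)$ with $|W|\ge1/\rho$ has subsets $A,B$, each of size at least $\rho|W|$, with $\pi(W)\ge\pi(A)+\pi(B)$.
\end{claim}

\begin{proof}
Take disjoint $W_1,\ldots,W_h\subseteq W$, each of size at least $|W|/(2h)$. For $i=1,2,\ldots$ in turn, look for a vertex of $W_i$ that, for each $l>i$, is joined to at least $\vep|W_l|$ vertices of $W_l$ in the way that $i$ is joined to $l$ in $H$. If there is one, replace each $W_l$ by the set of these vertices. All the sets keep size at least $\vep^h|W|/(2h)$. Since $G$ has no copy of $H$, the search fails for some $i$. So there exist $l>i$ and $A\subseteq W_i$, with $|A|\ge|W_i|/h$, such that each vertex of $A$ is joined in the prescribed way to fewer than $\vep|W_l|$ vertices of $W_l$.

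In the coloured case, let $a$ be the colour of $\{i,l\}$, and let $A_0$ be a largest subset of $A$ that misses $a$. In the oriented case, let $A_0$ be a largest acyclic subset of $A$. Let $B$ be the set of vertices of $W_l$ to which no vertex of $A_0$ is joined in the prescribed way. Since $|A_0|\le t$, we have $|B|\ge|W_l|/2$.

In the coloured case $\alpha_a(W)\ge\alpha_a(A)+\alpha_a(B)$, and $\alpha_b(W)\ge\max(\alpha_b(A),\alpha_b(B))$ for the other colours $b$. In the oriented case all arcs between $A_0$ and $B$ have the same direction. In both cases $\pi(W)\ge\pi(A)+\pi(B)$. This proves \cref{claim:double}.
\end{proof}

By induction, $\pi(W)\ge2^i$ whenever $|W|\ge\rho^{-i}$. Since $\log\pi(V(G))$ and $\log(1/\rho)$ are both $O(\log t)$, it follows that $\log n=O(\log^2t)$. This proves \cref{lem:classical}.
\end{proof}

Next we give the polynomial half of the dichotomy. This is the substitution argument of~\cite{APS}, and it also appears in~\cite[Corollary~2.8]{Haj}.

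\begin{lemma}\label{lem:poly}
If $H$ is decomposable and $|H|\ge2$, there exists $c>0$ such that $f_H(n)\ge n^c$.
\end{lemma}

\begin{proof}
We show by induction on $|H|$ that there is an integer $d$ with the following property: if $t\ge2$ and no set of $t$ vertices of $G$ misses a colour, then every set of at least $t^d$ vertices of $G$ contains a copy of $H$. The lemma follows from this. If $|H|=2$ we can take $d=1$.

Otherwise, $H$ is a join of two decomposable colourings, and one of them, $H_2$ say, has at least two vertices. Let $H_1$ be obtained from $H$ by deleting all but one vertex $v$ of $H_2$. Let $h=|H_1|$, let $d_1,d_2$ be the integers for $H_1,H_2$, and let $d=hd_1+d_2$.

Take a set of $N\ge t^d$ vertices, and put $r=t^{d_1}$. Each of its $r$-subsets contains a copy of $H_1$, so it contains at least $\binom Nh/\binom rh\ge(N/r)^h$ copies of $H_1$. Hence some copy of $H_1\setminus v$ extends to a copy of $H_1$ in at least $N/r^h\ge t^{d_2}$ ways. The set of possible images of $v$ contains a copy of $H_2$, and this completes a copy of $H$. This proves \cref{lem:poly}.
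\end{proof}

When there are many colours, the neighbourhood of a single vertex supplies many pieces at once, instead of two.

\begin{proof}[Proof of \cref{thm:many}]
A rainbow triangle is not decomposable, so the upper bound follows from \cref{thm:main}.

For the lower bound, let $G$ be an $n$-vertex $q$-colouring in which no triangle has three distinct nonzero colours, and let $t-1$ be the largest size of a set that misses a colour. We may assume that $t\le n$. Then $q\le\binom t2$, and in particular $t\ge4$.

Let $W\subseteq V(G)$ with $|W|\ge100t$. Call $v\in W$ \emph{$a$-poor} if it is joined in colour $a$ to fewer than $|W|/(100t)$ vertices of $W$. For each $a$, fewer than $|W|/10$ vertices are $a$-poor. Indeed, otherwise a greedy choice among them would give a set missing $a$ of size at least
\[\frac{|W|/10}{1+|W|/(100t)}\ge5t.\]
By averaging, some $v\in W$ is $a$-poor for fewer than $(q-2)/10$ of the colours $a\in\{2,\ldots,q-1\}$. So there are at least $q/2$ of these colours for which $v$ is not poor. The neighbourhoods of $v$ in $W$ in these colours are disjoint, and each has size at least $|W|/(100t)$. No pair between two of them has colour $1$, since with $v$ it would form a triangle with three distinct nonzero colours.

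By induction, every set of at least $(100t)^i$ vertices has a subset of size at least $(q/2)^i$ that misses colour $1$. Taking $i=\lfloor\log n/\log(100t)\rfloor$ gives $(q/2)^i<t$. Since $\log(q/2)\le2\log t$, we deduce that
\[\log n<\left(\frac{\log t}{\log(q/2)}+1\right)\log(100t)\le\frac{3\log t\,\log(100t)}{\log(q/2)}\le\frac{30\log^2t}{\log q}.\]
This proves \cref{thm:many}.
\end{proof}

\section{Corollaries}\label{sec:cor}

We begin with \cref{thm:simple,thm:dichotomy}. We use the following well-known fact.

\begin{lemma}\label{lem:gallai}
A nonempty colouring is decomposable if and only if it contains no rainbow triangle and no double path.
\end{lemma}

\begin{proof}
Decomposability passes to nonempty subsets, and neither a rainbow triangle nor a double path is a join. This gives one direction.

Conversely, let $H$ contain neither, with $|H|\ge2$. A theorem of Gallai~\cite{Gal} (see~\cite{GS}) says that, as $H$ has no rainbow triangle, its vertex set has a partition into at least two parts, such that all pairs between any two given parts have the same colour, and at most two colours occur between parts. Choose a vertex from each part. On these vertices, the pairs of one of the two colours form a graph with no induced four-vertex path. By a theorem of Seinsche~\cite{Sei}, this graph or its complement is disconnected. Hence $H$ is a join, and induction proves \cref{lem:gallai}.
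\end{proof}

\begin{proof}[Proof of \cref{thm:simple,thm:dichotomy}]
The lower bounds are \cref{lem:classical,lem:poly}. In each case where an upper bound is claimed, $H$ contains a colouring $H'$ that is not decomposable and misses a colour. This is immediate for \cref{thm:simple}, and follows from \cref{lem:gallai} for \cref{thm:dichotomy}. By permuting the colours, we may assume that $H'$ misses $0$, and by increasing $C$ we may assume that $n\ge q$. The colouring of \cref{thm:main} is then $H'$-free, and so $H$-free. This proves \cref{thm:simple,thm:dichotomy}.
\end{proof}

Next we turn to oriented graphs.

\begin{proof}[Proof of \cref{thm:oriented}]
The lower bound is in \cref{lem:classical}. For the upper bound, apply \cref{thm:core} with $K=\lceil\log n\rceil$ and $Q=2$. For each pair $\{x,y\}$ of level $j$ with $x_j=0$, put an arc from $x$ to $y$ if the pair has colour $1$, and from $y$ to $x$ if it has colour $2$. Blank pairs receive no arc.

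Any three vertices can be named $x,x',y$ so that $\{x,y\}$ and $\{x',y\}$ have the same level $j$, and then $x_j=x'_j$. If all three pairs have arcs, then by \cref{lem:triangle} the two arcs at $y$ both leave $y$ or both enter $y$. So there is no directed triangle, and hence no copy of $H$.

Suppose that $S$ is acyclic and $|S|\ge2^{600\lambda}$. Order $S$ so that all its arcs go forwards, and let $X,Y\subseteq S$ be as in \cref{thm:core}. Let $I$ be the shortest initial segment of $S$ that contains at least half of $X$ or at least half of $Y$. If $I$ contains at least half of $X$, then $Y\setminus I$ contains at least half of $Y$. So some pair between $X\cap I$ and $Y\setminus I$ has colour $2$, and its arc goes backwards, a contradiction. The other case is the same, using colour $1$. Keeping any $n$ vertices, this proves \cref{thm:oriented}.
\end{proof}

The \emph{hedgehog} $H_t$ is the $3$-uniform hypergraph with a \emph{body} of $t$ vertices, one further vertex for each pair of body vertices, and an edge joining each such pair to its further vertex. Let $r(H_t;3)$ be the least $n$ such that every $3$-colouring of the triples of an $n$-set contains a monochromatic $H_t$. Conlon, Fox and R\"odl~\cite{CFR} showed that the corresponding number is polynomial in $t$ for two colours and exponential for four. For three colours they proved that $r(H_t;3)\le t^{O(\log t)}$, and related the problem to rainbow triangles. Their upper bound turns out to be nearly sharp.

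\begin{theorem}\label{thm:hedgehog}
There exists $c>0$ such that $r(H_t;3)\ge t^{c\log t/\log\log t}$ for all large $t$. Consequently $r(H_t;3)=t^{(\log t)^{1+o(1)}}$.
\end{theorem}

\begin{proof}
We use the reduction of~\cite{CFR}. Let $n=\lceil t^{c\log t/\log\log t}\rceil$. If $c$ is small enough, \cref{thm:main} with $q=4$ gives a colouring on $n$ vertices in which no set of $t$ vertices misses a colour, and no triangle has all three of the colours $1,2,3$. Give each triple a colour in $\{1,2,3\}$ that it misses. If there were a hedgehog with all its edges of colour $a$, then its body would miss $a$, which is impossible. This proves \cref{thm:hedgehog}.
\end{proof}

Finally, R\"odl's theorem~\cite{Rod} says that for every graph $H$ and every $\vep>0$ there exists $\delta>0$ such that every $H$-free graph $G$ has a set $S$ of at least $\delta|G|$ vertices on which $G$ or its complement has maximum degree at most $\vep|S|$. Fox and Sudakov~\cite{FS} showed that one can take $\delta=2^{-O(\log^2(1/\vep))}$, and in~\cite{BNSS} this was improved to $2^{-O(\log^2(1/\vep)/\log\log(1/\vep))}$. With three or more colours, nothing better than the last bound can hold.

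\begin{theorem}\label{thm:rodl}
For every $q\ge3$ there exists $c>0$ such that for all sufficiently small $\vep>0$, there is a $q$-colouring $G$, with no double path in colours $1,2$, that has the following property. If some colour has maximum degree at most $\vep|S|$ on $S\subseteq V(G)$, then
\[|S|\le2^{-c\log^2(1/\vep)/\log\log(1/\vep)}\,|G|.\]
\end{theorem}

\begin{proof}
Let $n=\lceil2^{2c\log^2(1/\vep)/\log\log(1/\vep)}\rceil$. If $c$ is small enough, \cref{thm:main} gives a colouring $G$ on $n$ vertices, with no double path in colours $1,2$, in which every set that misses a colour has size less than $1/(2\vep)$. If colour $a$ has maximum degree at most $\vep|S|$ on $S$, then a greedy choice gives a subset of $S$ that misses $a$ and has size at least $|S|/(\vep|S|+1)$. Hence $|S|<1/\vep\le n^{1/2}$, for small $\vep$. This proves \cref{thm:rodl}.
\end{proof}

\end{document}
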